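\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{stm}[thm]{Statement}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Absolutely continuous spectrum at arbitrary coupling]{Absolutely continuous spectrum at arbitrary coupling for quasi-periodic operators on $\Z^d$ with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

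\begin{abstract}
We prove that quasi-periodic operators on $\Z^d$ with hopping $-|n|^{-a}$, $d<a<2d$, have purely absolutely continuous spectrum near the bottom of the spectrum. This holds for every real analytic potential on the circle, however large, for almost every frequency, and for every phase. The result covers dipolar hopping on $\Z^2$ and the fractional Laplacians $(-\Delta)^s$, $0<s<1$, in every dimension $d\ge2$. It follows from non-perturbative Green's function estimates for the Aubry dual operator, whose potential has a singular point.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the quasi-periodic (QP) operator
\begin{align}\label{model}
(H(\theta)\psi)(n)=-\sum_{k\in\Z^d\setminus\{0\}}J(k)\psi(n+k)+V(\theta+n\cdot\omega)\psi(n)
\end{align}
on $\ell^2(\Z^d)$, $d\ge1$. Here $\theta\in\T=\R/\Z$, and $V:\T\to\R$ is real analytic. We assume nothing about the size or the shape of $V$. The main example of hopping is
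\begin{align}\label{hop}
J(k)=|k|^{-a},\qquad d<a<2d,
\end{align}
where $|\cdot|$ is the Euclidean norm. Throughout, $a\in(d,2d)$ and $\alpha=a-d$, and $\tau$ is a fixed number with
\begin{align}\label{tau}
\frac1d<\tau<\frac1{\max(\alpha,d-1)}.
\end{align}
For $\kappa>0$, let $DC_{\tau,\kappa}$ be the set of $\omega\in[0,1]^d$ such that $1,\omega_1,\dots,\omega_d$ are rationally independent and
\begin{align}\label{dc}
\|m\omega\|_\T:=\dist(m\omega,\Z^d)\ge\kappa|m|^{-\tau}\quad\text{for all } m\in\Z\setminus\{0\}.
\end{align}
Since $\tau>1/d$, the union of these sets over $\kappa>0$ has full measure. For such $\omega$ the spectrum of $H(\theta)$ does not depend on $\theta$, and we put $E_0=\inf\spec H(\theta)$. Our goal is to determine the spectral type near $E_0$.

When the hopping is short-range, a strong QP potential localizes all states. For cosine type potentials this goes back to Sinai \cite{Sin87}, Fr\"ohlich-Spencer-Wittwer \cite{FSW90} and Chulaevsky-Dinaburg \cite{CD93}. For general analytic $V$ it is due to Eliasson \cite{Eli97} on $\Z$ and to Cao-Shi-Zhang \cite{CSZ26} on $\Z^d$. Shi-Wen \cite{SW24} showed that localization for cosine type potentials survives power-law hopping with a sufficiently large exponent; see also Cai-Lv-Shan-Wang \cite{CLSW26}. For Lipschitz monotone potentials, Cao-Shi-Wang \cite{CSW26} recently proved localization at large coupling as soon as the decay exponent exceeds the Diophantine exponent. For typical frequencies this covers every $a>d$. It is natural to ask whether the same holds for analytic potentials.

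Numerical work suggests that it does not. Deng, Ray, Sinha, Shlyapnikov and Santos \cite{DRS19} studied \eqref{model} with $d=1$, $J(k)=|k|^{-a}$ and a cosine potential, motivated by experiments with trapped ions and polar molecules. For $a<2$ they found a region of extended states at the lowest energies even for very strong potentials (see note [46] in \cite{DRS19}). We are not aware of a proof in the literature.

For non-separable QP operators in dimension $d\ge2$, the results on absolutely continuous (AC) spectrum known to us treat the potential as a perturbation. At small coupling on $\Z^d$, Bourgain \cite{Bou05,Bou07} constructed extended states, and Kr\"uger \cite{Kru13} obtained an AC component, leaving its purity open. Karpeshina-Parnovski-Shterenberg \cite{KPS20} obtained AC spectrum at high energy on $\R^d$. On $\Z$, Bjerkl\"ov \cite{Bje06} found specially designed large analytic potentials with zero Lyapunov exponent at the lowest energy.

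We show that in the range \eqref{hop} the low-energy spectrum is purely AC in every dimension and for every analytic potential.

\subsection{Main results}

We begin with the class of hoppings. Write $\ee(t)=e^{2\pi it}$ and
\[
W(x)=-\sum_{k\ne0}J(k)\ee(k\cdot x),\qquad x\in\T^d.
\]
Let $\mathscr J_a$ be the set of even summable $J$ such that, for some $c_0\in(0,1)$ and $C_0$, we have $J(k)\ge c_0|k|^{-a}$ for all $k\neq0$, and:
\begin{itemize}
\item[(W1)] $|W(x)-W(0)|\le C_0\|x\|_\T^{c_0}$.
\item[(W2)] For $x\in\R^d\setminus\Z^d$, $W$ extends holomorphically, with modulus at most $C_0$, to the polydisc with center $x$ and radius $c_0\|x\|_\T$.
\item[(W3)] For $y\in\R^d$ with $0<|y|\le c_0$, the function $s\mapsto W(e^{-s}y)$ extends holomorphically to $\Re s>-1$, with modulus at most $C_0(1+|s|)$.
\end{itemize}

\begin{rem}\label{ex}
The class $\mathscr J_a$ contains the following hoppings (see Appendix \ref{app}).
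\begin{itemize}
\item \textit{Example 1}: $J(k)=|k|^{-a}$. The case $d=2$, $a=3$ is dipolar hopping in the plane.
\item \textit{Example 2}: the hopping of the discrete fractional Laplacian $(-\Delta)^s$, where $0<s<\min(1,d/2)$ and $a=d+2s$.
\end{itemize}
\end{rem}

The Aubry dual of \eqref{model} acts on $\ell^2(\Z)$ by
\begin{align}\label{dual}
(K(x)\varphi)(m)=\sum_{l\in\Z}\hat V(m-l)\varphi(l)+W(x+m\omega)\varphi(m),\qquad x\in\T^d.
\end{align}
Let $T_\Lambda(E;x)$ be the restriction of $K(x)-E$ to $\Lambda\subset\Z$. For a matrix $A$ indexed by integers, put
\begin{align}\label{norm}
\|A\|_\g=\sup_m\sum_l|A(m,l)|e^{\g|m-l|}.
\end{align}
We set $\|A^{-1}\|_\g=\infty$ if $A$ is singular. Our spectral results rest on the following estimate.

\begin{thm}\label{ge}
Let $d<a<2d$, $J\in\mathscr J_a$ and $\kappa>0$, and let $V$ be real analytic. There are $b,\sigma\in(0,1)$, depending only on $d,a,\tau$, and $\eta,\g,N_0>0$, depending also on $J,V,\kappa$, with the following property. If $\omega\in DC_{\tau,\kappa}$, $E\in[E_0-2\eta,E_0+2\eta]$ and $N\ge N_0$, then
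\[
\mes\big\{x\in\T^d:\ \|T_{[1,N]}^{-1}(E;x)\|_\g>e^{N^b}\big\}\le e^{-N^\sigma}.
\]
\end{thm}

From now on $I=[E_0-\eta,E_0+\eta]$.

\subsubsection{Absolutely continuous spectrum}
This is our main result.

\begin{thm}\label{ac}
In the setting of Theorem \ref{ge}, the following holds for a.e.\ $\omega\in DC_{\tau,\kappa}$ and every $\theta\in\T$. The spectral subspace of $H(\theta)$ for $[E_0,E_0+\eta)$ is nonzero, and $H(\theta)$ has purely absolutely continuous spectrum on it.
\end{thm}

\begin{rem}\
\begin{itemize}
\item Since $\kappa$ is arbitrary, the theorem covers a.e.\ $\omega\in[0,1]^d$, with $\eta$ depending on $\omega$. It applies to $V=\lambda\cos2\pi\theta$ for every $\lambda$. Thus the localization theorems of \cite{SW24,CLSW26} do not extend to $a<2d$, and \cite{CSW26} has no analogue for analytic potentials in this range.
\item If the hopping has the opposite sign, the theorem applies to the top of the spectrum.
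\item We make no claim about the rest of the spectrum, or about $a\ge2d$.
\end{itemize}
\end{rem}

\subsubsection{Localization for the dual operator}

\begin{thm}\label{al}
In the setting of Theorem \ref{ge}, for a.e.\ $\omega\in DC_{\tau,\kappa}$ and a.e.\ $x\in\T^d$, the spectral subspace of $K(x)$ for $I$ has an orthonormal basis of eigenvectors $\varphi$ with $|\varphi(m)|\le C_\varphi e^{-\g|m|/8}$.
\end{thm}

\begin{rem}
Here the potential $W$ may be arbitrarily small compared with the hopping $\hat V$. Each such $\varphi$ gives a Bloch wave $\ee(n\cdot x)\sum_m\varphi(m)\ee(m(\theta+n\cdot\omega))$ of $H(\theta)$.
\end{rem}

\subsubsection{Absence of eigenvalues}
The null set of frequencies removed in Theorem \ref{ac} is not explicit. A weaker conclusion needs no such removal.

\begin{thm}\label{noev}
In the setting of Theorem \ref{ge}, $H(\theta)$ has no eigenvalue in $I$, for every $\omega\in DC_{\tau,\kappa}$ and every $\theta\in\T$.
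\end{thm}

For $d=1$ this includes the golden mean, which is the frequency used in \cite{DRS19}.

\subsection{Ideas of the proof and new ingredients}
The exponent $2d$ has a heuristic explanation. The sites $n$ at which $\theta+n\cdot\omega$ is within $R^{-d}$ of a minimum of $V$ are about $R$ apart. Their energies differ by $O(R^{-2d})$, while the direct hopping between them is $R^{-a}$. If $a<2d$, the hopping dominates for large $R$, whatever the size of $V$.

The proof is carried out for $K(x)$. It uses the multi-scale analysis (MSA) of Bourgain-Goldstein-Schlag \cite{BGS02} and the frequency elimination of Bourgain-Goldstein \cite{BG00}; see \cite{Bou05,JLS20} for long-range versions. Green's functions are combined through approximate left inverses, as in \cite{BB13,Shi21,SW24}. Three further ingredients are needed.

(1) There is no small parameter to start the MSA. We view $x$ as a magnetic phase and keep the remainder in the diamagnetic inequality (cf.\ \cite{Sim76}). Summing this remainder over the long jumps $k$ for which $\|k\cdot\omega\|_\T$ is small, we find that $K(x)-E_0\gg\ell^{-2}$ on most intervals of length $\ell$. This is where $a<2d$ is used.

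(2) Cartan's estimate cannot be applied across the singular point of $W$, and a neighborhood of that point is too large to discard. We use a logarithmic coordinate along rays. A lower bound for a determinant then passes from distance $r$ to distance $\varrho$ from the singularity, and its logarithm loses only a power of $\log(r/\varrho)$.

(3) To pass from dual localization to AC spectrum, one needs the eigenvalues of $K(x)$ to have nonzero gradient. In \cite{GS08,Kru13} such information is obtained with the help of eigenvalue separation. We instead approximate an eigenvalue exponentially well by semi-algebraic functions of polynomial degree. This needs neither separation nor simplicity.

\subsection{Structure of the paper}
We fix notation in \S\ref{not} and collect tools in \S\ref{pre}. Theorem \ref{ge} is proved in \S\ref{green}. Theorems \ref{al}, \ref{ac} and \ref{noev} are proved in \S\ref{loc}, \S\ref{acs} and \S\ref{abs}, respectively. The appendix contains the facts about $W$.

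\section{The notation}\label{not}
\begin{itemize}
\item Constants $c,C>0$ may depend on $d,a,\tau,\kappa,J,V$, but not on $\omega\in DC_{\tau,\kappa}$, $x$, $E$ or the scale. The same applies to the meaning of ``large''.
\item Intervals of sites are intervals in $\Z$, and $\delta_m$ is a standard basis vector. We write $\mathcal R_\Lambda$ for restriction to $\Lambda$, $A_{\Lambda\Lambda'}=\mathcal R_\Lambda A\mathcal R_{\Lambda'}$ and $A_\Lambda=A_{\Lambda\Lambda}$. Note that $T_{\Lambda+m}(E;x)$ is a translate of $T_\Lambda(E;x+m\omega)$.
\item We fix $\rho\in(0,1]$ with $C_V:=1+\sum_m|\hat V(m)|e^{2\rho|m|}<\infty$. All rates used in \eqref{norm} lie in $[0,\rho]$.
\item $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. For Hermitian $A$, $\|A\|\le\|A\|_0$.
\item $Q(x,R)=x+[-R,R]^d$ is the cube of radius $R$ about $x$. In semi-algebraic statements, $\T^d$ is identified with $[0,1)^d$.
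\item An \emph{$n$-partition} of an interval is a partition into intervals, called \emph{blocks}, with lengths in $[n,2n)$. Every interval with at least $n$ sites has one.
\end{itemize}

\section{Preliminaries}\label{pre}

\subsection{Aubry duality}
The map $\ee(m\theta)\delta_n\mapsto\ee(-n\cdot(x+m\omega))\delta_m$ extends to a unitary operator from $L^2(\T\times\Z^d)$ to $L^2(\T^d\times\Z)$. A check on these basis vectors shows that it conjugates $\int^\oplus H(\theta)d\theta$ to $\int^\oplus K(x)dx$ (cf.\ \cite{GJLS97}). Both families are norm continuous and covariant under minimal translations. Hence all $H(\theta)$ and all $K(x)$ have the same spectrum. In particular,
\begin{align}\label{pos}
K(x)\ge E_0\quad\text{for all }x.
\end{align}
Taking $n=0$, we also get for bounded Borel $g$
\begin{align}\label{four}
\int_\T\ee(-m\theta)\la\delta_0,g(H(\theta))\delta_0\ra\,d\theta=\int_{\T^d}\la\delta_m,g(K(x))\delta_0\ra\,dx.
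\end{align}

\subsection{Perturbation argument and left inverses}
The norm \eqref{norm} is submultiplicative. So the Neumann series gives
\begin{align}\label{neu}
\|A^{-1}\|_\g\|P\|_\g\le\tfrac12\ \Longrightarrow\ \|(A+P)^{-1}\|_\g\le2\|A^{-1}\|_\g.
\end{align}
In this subsection and the next, $T$ is the sum of $(\hat V(m-l))_{m,l}$ and any complex diagonal matrix. Suppose $T\psi=0$ on $\Z$, $|\psi(l)|\le1+|l|$ and $U$ is finite. Then $\mathcal R_U\psi=-T_U^{-1}T_{UU^c}\psi$, and hence
\begin{align}\label{poi}
|\psi(m)|\le C_V\|T_U^{-1}\|_\g\sup_{l\notin U}(1+|l|)e^{-\g|m-l|},\qquad m\in U.
\end{align}

The next lemma is an exponentially weighted form of the left inverse construction in \cite{BB13,Shi21,SW24}.

\begin{lem}\label{glue}
Let $G$ be a union of blocks of an $n$-partition, and let $0\le\g<\g'\le\rho$. Suppose $\|T_U^{-1}\|_{\g'}\le M$ whenever $U\subset G$ is a union of at most three consecutive blocks. If $2C_VM\le e^{(\g'-\g)n}$, then $\|T_G^{-1}\|_\g\le2M$.
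\end{lem}
\begin{proof}
For $m\in G$, let $U_m$ be the union of the block of $m$ and those adjacent blocks that lie in $G$. Then $|m-l|>n$ for $l\in G\setminus U_m$. Let the $m$-th row of $L$ be the $m$-th row of $T_{U_m}^{-1}$, extended by zero. Then $\|L\|_{\g'}\le M$ and $LT_G=1+P$. Here $P(m,l)=0$ for $l\in U_m$, and $P(m,l)=\sum_jL(m,j)\hat V(j-l)$ otherwise. Thus $\|P\|_\g\le e^{-(\g'-\g)n}MC_V\le\frac12$, and $T_G^{-1}=(1+P)^{-1}L$.
\end{proof}

\subsection{Schur complement and Hadamard type estimate}
\begin{lem}\label{schur}
Let a finite set $\Lambda$ be the disjoint union of $G$ and $B\neq\emptyset$, with $T_G$ invertible. Put $S=T_B-T_{BG}T_G^{-1}T_{GB}$. Then $T_\Lambda$ is invertible if and only if $S$ is. In that case $S^{-1}=(T_\Lambda^{-1})_B$, and
\begin{gather}
\|T_\Lambda^{-1}\|_\g\le4C_V^2(1+\|T_G^{-1}\|_\g)^2(1+\|S^{-1}\|_\g),\label{s1}\\
|\det S|\ge\|T_\Lambda^{-1}\|_0^{-\#B},\qquad \|S^{-1}\|_\g\le\#B\,\frac{\|S\|_\g^{\#B-1}}{|\det S|}.\label{s2}
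\end{gather}
\end{lem}
\begin{proof}
Everything up to \eqref{s1} follows from the block inversion formula. A $j\times j$ matrix satisfies $|\det A|\le\|A\|_0^j$. Applied to $S^{-1}$, this gives the first bound in \eqref{s2}. The two matrices $(e^{\pm\g(m-l)}S(m,l))$ are conjugate to $S$ and have $0$-norm at most $\|S\|_\g$. Cramer's rule for them gives $e^{\g|m-l|}|S^{-1}(m,l)|\le\|S\|_\g^{\#B-1}/|\det S|$.
\end{proof}

\subsection{Estimates for holomorphic functions}
We use Cartan's estimate in several variables in the following form; see \cite[\S2]{GS08} and \cite[Chapter 14]{Bou05}.

\begin{lem}\label{cartan}
Let $A,h\ge1$. Let $f$ be holomorphic, with $|f|\le e^A$, on the polydisc of radius $20R$ about $x_0\in\R^d$. If $|f|\ge e^{-A}$ at some point of $Q=Q(x_0,R)$, then
\[
\mes\{x\in Q:\ |f(x)|<e^{-hA}\}\le Ce^{-ch^{1/d}}\mes Q,
\]
where $c,C$ depend only on $d$.
\end{lem}

Near the singularity of $W$ we also need the next lemma.

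\begin{lem}\label{half}
Let $A\ge1$, $t_0\ge0$ and $0<c<1$. Let $g$ be holomorphic on $\Pi=\{\Re s>-1\}$, with $|g(s)|\le e^A(1+|s|)$ and $|g(0)|\ge e^{-A}$. Then
\[
\max_{[t_0,t_0+c]}|g|\ge\exp\big(-C(c)A(1+t_0)^2\big).
\]
\end{lem}
\begin{proof}
The function $u(s)=-\log|g(s)/(4e^A(2+s))|$ is nonnegative and superharmonic on $\Pi$, and $u(0)\le5A$. Put $\Sigma=[t_0,t_0+c]$ and consider the Green potential
\[
P(s)=\int_\Sigma\log\Big|\frac{s+t+2}{s-t}\Big|\,dt.
\]
It is continuous, it is harmonic on $\Pi\setminus\Sigma$, and it vanishes on $\partial\Pi$ and at infinity. The integrand is at most $\log(1+(2t_0+4)/|s-t|)$, so $\sup P\le C(1+t_0)$. Also $P(0)\ge c/(1+t_0)$. The minimum principle on $\Pi\setminus\Sigma$ gives $u\ge(\min_\Sigma u)P/\sup P$ throughout $\Pi$. At $s=0$ this yields $\min_\Sigma u\le C(c)A(1+t_0)^2$.
\end{proof}

\subsection{Semi-algebraic sets}
A subset of $\R^k$ is semi-algebraic of degree at most $D\ge2$ if it is a Boolean combination of $s$ polynomial inequalities of degree at most $s'$, where $ss'\le D$. The degree of a function is that of its graph. We use three known facts. In them, $C$ depends only on the number of variables.

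\begin{itemize}
\item[(S1)] A set defined by a first order formula, in a bounded number of real variables, from a bounded number of sets of degree at most $D$ has degree at most $D^C$ \cite{BPR96}. Moreover, almost every point of the domain of a semi-algebraic function has a neighborhood on which the function is defined and $C^2$.
\item[(S2)] If $Y\subset[0,1]^k$ has degree at most $D$ and $0<r\le1$, then the $r$-neighborhood of $\partial Y$ has measure at most $D^Cr$. This follows from \cite{Won93}, because $\partial Y$ lies in the zero set of a nonzero polynomial of degree at most $D$.
\item[(S3)] (\cite[Lemma 9.9]{Bou05}.) Let $\mathcal S\subset[0,1]^d\times[0,1]^d$, with coordinates $(\omega,y)$, have degree at most $D$ and measure less than $\mu$, where $\log D\ll\log(1/\mu)$. Let $r>\mu^{1/(2d)}$. Then $\mathcal S=\mathcal S_1\cup\mathcal S_2$, where the projection of $\mathcal S_1$ to the $\omega$-space has measure at most $D^Cr$, and
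\[
\mes_d(\mathcal S_2\cap\mathcal L)\le D^Cr^{-1}\mu^{1/(2d)}
\]
for every affine $d$-plane $\mathcal L$ on whose direction space each $\omega$-coordinate vector has projection of length less than $r/100$.
\end{itemize}

\begin{lem}\label{sa}
{\rm(1)} Suppose $Y\subset[0,1]^d$ has degree at most $D$ and contains no ball of radius $r\le\frac12$. Then $\mes Y\le D^Cr$, and every $2r$-separated subset of $Y$ has at most $D^Cr^{1-d}$ points.

{\rm(2)} Suppose the sets $Y_N\subset[0,1]^d$ have degree at most $N^C$. Then there is $C'$ such that, for a.e.\ $x$ and all $N\ge N(x)$, the ball of radius $N^{-C'}$ about $x$ is contained in $Y_N$ or disjoint from it.
\end{lem}
\begin{proof}
In (1), every point of $Y$ is within $r$ of $\partial Y$. The open $r$-balls about $2r$-separated points of $Y$ are disjoint and lie within $2r$ of $\partial Y$. So both bounds follow from (S2). For (2), choose $C'$ so that the $N^{-C'}$-neighborhood of $\partial Y_N$ has measure at most $N^{-2}$, and use the Borel-Cantelli lemma.
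\end{proof}

\begin{lem}\label{approx}
For large $n$ there is a real $\Z^d$-periodic function $W_n$ with $|W-W_n|\le e^{-n}$, and a partition of $[0,1)^d$ into at most $Cn$ cubes, on each of which $W_n$ is a polynomial of degree at most $Cn$.
\end{lem}
The proof is in Appendix \ref{app}. We write $K^{(n)}$ and $T^{(n)}$ for the operators with $W_n$ in place of $W$. Let $L\ge n$. Then $L^{C(d)}$ hyperplanes cut the $(x,\omega)$-space $[0,1]^{2d}$ into at most $L^{C(d)}$ cells, of all dimensions, on which every $W_n(x+m\omega)$ with $|m|\le L$ is a polynomial. On each cell, every minor of $T^{(n)}_{[-L,L]}(E;x)$ is therefore a polynomial in $(x,\omega,E)$ of degree at most $CL^2$. All degree bounds below follow from this observation, Cramer's rule and (S1).

\section{Quantitative Green's function estimates}\label{green}

In this section $\omega\in DC_{\tau,\kappa}$ unless stated otherwise. By \eqref{tau} we may define
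\[
\delta=1-\tau(d-1)\in(0,1],\qquad b=1-\frac\delta2,\qquad\beta=\frac\delta4,
\]
and choose $p\in(\tau,1/\alpha)$. Put $\xi=(1-p\alpha)/4>0$. Fix $\ep>0$ and $\sigma$ with
\begin{align}\label{par}
1+\ep<\frac p\tau,\qquad\ep\max(1,\alpha)<\xi,\qquad\sigma=\min\Big(\frac{\beta\xi}2,\frac\delta{8(d+1)}\Big).
\end{align}

\subsection{A diamagnetic lower bound}

\begin{lem}\label{dia}
Let $\ell$ be large and $0<r\le1$. Suppose $\|x+m\omega\|_\T\ge r$ for all $|m|\le\ell^{1+\ep}$. Then
\[
T_{[-\ell,\ell]}(E_0;x)\ge c\,r^\alpha\ell^{-1-\ep\alpha}.
\]
Neither $c$ nor the threshold for $\ell$ depends on $r$.
\end{lem}
\begin{proof}
For a unit vector $\varphi\in\ell^2(\Z)$, put $f(\theta)=\sum_m\varphi(m)\ee(m\theta)$ and
\[
\Gamma(t)=\sum_m|\varphi(m)|^2\ee(mt)=\int_\T\overline{f(\theta)}f(\theta+t)\,d\theta.
\]
Then
\[
\la\varphi,K(x)\varphi\ra=\int_\T V|f|^2-\sum_{k\neq0}J(k)\Re\big(\ee(k\cdot x)\Gamma(k\cdot\omega)\big).
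\]
Apply this identity and \eqref{pos} with $x=0$ and with $|f|$ in place of $f$. Since $\int|f(\theta)||f(\theta+t)|d\theta\ge|\Gamma(t)|$ and $J\ge0$, we get $E_0\le\int V|f|^2-\sum_kJ(k)|\Gamma(k\cdot\omega)|$. Therefore
\begin{align}\label{rem}
\la\varphi,(K(x)-E_0)\varphi\ra\ge\sum_{k\ne0}J(k)\Delta_k,\qquad \Delta_k=|\Gamma(k\cdot\omega)|-\Re\big(\ee(k\cdot x)\Gamma(k\cdot\omega)\big).
\end{align}
Note that $\Delta_k\ge0$ and $\Delta_0=0$.

Now let $\varphi$ be supported in $[-\ell,\ell]$. Put $L=100\ell$ and $R=\ell^\ep/r\ge1$. If $\|k\cdot\omega\|_\T\le1/L$, then $|\Gamma(k\cdot\omega)-1|\le2\pi\ell/L<\frac1{10}$, so that
\begin{align}\label{dk}
\Delta_k\ge\tfrac45-\cos2\pi k\cdot x.
\end{align}
Choose nonzero even smooth functions $\chi:\R\to[0,1]$ and $\tilde\chi:\R^d\to[0,1]$, supported in the unit balls, with nonnegative Fourier transforms. Convolution squares of small even bumps will do. Define
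\[
w(k)=\tilde\chi(k/R)\sum_{j\in\Z}\chi(L(k\cdot\omega+j))\in[0,1].
\]
By Poisson summation, first in $j$ and then in $k$,
\[
Z(y):=\sum_{k\in\Z^d}w(k)\cos2\pi k\cdot y=\frac{R^d}L\sum_{m\in\Z}\hat\chi\Big(\frac mL\Big)\sum_{n\in\Z^d}\hat{\tilde\chi}\big(R(y+m\omega+n)\big).
\]
All terms on the right are nonnegative, so $Z(0)\ge cR^d/L$. For every $q$, the inner sum is at most $C_q(1+R\|y+m\omega\|_\T)^{-q}$. Take $y=x$. We use the hypothesis for $|m|\le\ell^{1+\ep}$ and the decay of $\hat\chi$ for the other $m$. This gives $Z(x)\le C_q\ell^{1+\ep-q\ep}R^d/L$. Choosing $q$ large, we get $Z(x)\le\frac12Z(0)$ for large $\ell$.

Since $J(k)\ge c_0R^{-a}w(k)$ for $k\ne0$, \eqref{rem} and \eqref{dk} yield
\[
\la\varphi,(K(x)-E_0)\varphi\ra\ge c_0R^{-a}\big(\tfrac45Z(0)-Z(x)\big)\ge cR^{-\alpha}\ell^{-1}.\qedhere
\]
\end{proof}

\subsection{The initial step}
At the single energy $E_0$ we can treat all large scales directly.

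\begin{lem}\label{init}
For all large $N$,
\[
\mes\big\{x:\ \|T_{[1,N]}^{-1}(E_0;x)\|_{2N^{-\beta}}>\tfrac12e^{N^b}\big\}\le e^{-N^\sigma}.
\]
\end{lem}
\begin{proof}
Let $\Lambda=[1,N]$, $T=K(x)-E_0$ and $\ell=\lfloor N^\beta/2\rfloor$. Outside a set of $x$ of measure at most $e^{-N^\sigma}$, we have $\|x+m\omega\|_\T\ge e^{-2N^\sigma}$ for all $|m|\le N^{1+\ep}$. Fix such an $x$. Lemma \ref{dia} at scale $N$ gives
\begin{align}\label{gap}
T_\Lambda\ge\mu:=e^{-3\alpha N^\sigma}.
\end{align}

Call $m\in\Z$ singular if $\|x+m\omega\|_\T<\ell^{-p}$. By \eqref{dc}, singular sites are at least $c\ell^{p/\tau}\gg\ell^{1+\ep}$ apart. Take an $\ell$-partition of $\Lambda$. Let $B$ be the union of the blocks whose first site is within $(6\ell)^{1+\ep}$ of a singular site, and let $G=\Lambda\setminus B$. Then $B$ splits into clusters of diameter at most $C\ell^{1+\ep}$, at mutual distance at least $\ell$.

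Let $U\subset G$ be a union of at most three consecutive blocks. Apply Lemma \ref{dia} at scale $6\ell$, centered at the first site of $U$, with $r=\ell^{-p}$. By \eqref{par}, $T_U\ge c\ell^{3\xi-2}$. We now use the Combes-Thomas argument \cite{CT73}. For $t=\pm3\ell^{\xi-1}$, the Hermitian part of the matrix $(e^{t(m-l)}T_U(m,l))$ differs from $T_U$ by $(\hat V(m-l)(\cosh(t(m-l))-1))$. The latter has norm at most $Ct^2\le C\ell^{2\xi-2}$. So the Hermitian part is at least $\ell^{-2}$, and
\[
|T_U^{-1}(m,l)|\le\ell^2e^{-3\ell^{\xi-1}|m-l|}.
\]
Lemma \ref{glue} with $M=6\ell^3$ gives $\|T_G^{-1}\|_{2\ell^{\xi-1}}\le12\ell^3$. If $B$ is empty, we are done.

Otherwise, let $S$ be the Schur complement in Lemma \ref{schur}. Then $\|S\|_{2\ell^{\xi-1}}\le C\ell^3$. Also $S\ge\mu$, by \eqref{gap} and $S^{-1}=(T_\Lambda^{-1})_B$. Write $S=S_0+S_1$, where $S_0$ is the direct sum of the restrictions of $S$ to the clusters. Then $S_0\ge\mu$, so
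\[
\|S_0^{-1}\|_{1/\ell}\le\mu^{-1}e^{C\ell^\ep},\qquad\|S_1\|_{1/\ell}\le C\ell^3e^{-2\ell^\xi}.
\]
By \eqref{par}, $N^\sigma+\ell^\ep=o(\ell^\xi)$. Hence \eqref{neu} applies to $S_0+S_1$, and \eqref{s1} gives $\|T_\Lambda^{-1}\|_{1/\ell}\le e^{\ell^\xi}\le\frac12e^{N^b}$. Finally, $1/\ell\ge2N^{-\beta}$.
\end{proof}

\subsection{The induction statement and the singular sets}
A small constant $c_1=c_1(d,a,\tau)$ will be fixed in \eqref{c1}. After that we choose a large integer $N_0$ and set
\[
N_*=N_0^{1/c_1},\qquad\eta=e^{-N_*},\qquad\g=N_*^{-\beta},\qquad\g_N=\g+N^{-\beta}.
\]
The conditions imposed on $N_0$ below do not involve $\g$ or $\eta$.

\begin{stm}[called $\mathscr P_N$]
For all $\omega\in DC_{\tau,\kappa}$ and all real $E$ with $|E-E_0|\le2\eta$,
\[
\mes\big\{x:\ \|T^{-1}_{[1,N]}(E;x)\|_{\g_N}>e^{N^b}\big\}\le e^{-N^\sigma}.
\]
\end{stm}

For $N_0\le N\le N_*$ we have $\g_N\le2N^{-\beta}$, so $\mathscr P_N$ follows from Lemma \ref{init} and \eqref{neu}.

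Let $n\ge N_0$, $E\in\R$, and let $\omega\in[0,1]^d$ be arbitrary. Define $Y_n(E,\omega)$ to be the set of $x\in[0,1)^d$ with the following property. For some interval $U\subset[-6n,6n]$ with $n\le\#U\le6n$, either $T_U^{(n)}(E;x)$ is singular, or
\[
|(T_U^{(n)})^{-1}(m,l)|>2e^{(6n)^b-\g_{6n}|m-l|}\quad\text{for some }m,l\in U.
\]
The set $\{(x,\omega,E):x\in Y_n(E,\omega)\}$ is semi-algebraic of degree at most $n^{C(d)}$.

\begin{lem}\label{sing}
{\rm(1)} Let $G$ be a union of blocks of an $n$-partition, and suppose $x+m\omega\notin Y_n(E,\omega)$ for the first site $m$ of each of these blocks. Then every complex diagonal $P$ with $\|P\|\le e^{-n/2}$ satisfies
\[
\|(T_G(E;x)+P)^{-1}\|_{\g_{12n}}\le e^{8n^b}.
\]

{\rm(2)} Suppose $\mathscr P_{n'}$ holds for $n\le n'\le6n$. Let $\omega\in DC_{\tau,\kappa}$ and $|E-E_0|\le2\eta$. Then
\begin{align}\label{mesY}
\mes Y_n(E,\omega)\le Cn^2e^{-n^\sigma}.
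\end{align}
Moreover, there is $C_1=C_1(d)$ such that for all $x$ and all $n\le L\le e^{n^{\sigma/2}}$,
\begin{align}\label{sub}
\#\{|m|\le L:\ x+m\omega\in Y_n(E,\omega)\}\le n^{C_1}L^{1-\delta}.
\end{align}
\end{lem}
\begin{proof}
(1) Let $U\subset G$ consist of at most three consecutive blocks. By the definition of $Y_n$ and \eqref{neu}, $\|(T_U+P_U)^{-1}\|_{\g_{6n}}\le24ne^{(6n)^b}\le e^{7n^b}$. Since $(\g_{6n}-\g_{12n})n\ge cn^{1-\beta}\gg n^b$, Lemma \ref{glue} applies.

(2) If $\|T_U^{-1}\|_{\g_{\#U}}\le e^{(\#U)^b}$ for all the $O(n^2)$ intervals in the definition, then $x\notin Y_n$ by \eqref{neu}. This proves \eqref{mesY}. The points $x+m\omega$, $|m|\le L$, are $2r$-separated with $r=\frac12\kappa(2L)^{-\tau}$. By \eqref{mesY}, $Y_n$ contains no ball of radius $r$. Since $\tau(d-1)=1-\delta$, Lemma \ref{sa}(1) gives \eqref{sub}.
\end{proof}

We now fix
\begin{align}\label{c1}
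c_1=\frac{\delta}{8(C_1+2+2/\sigma)}.
\end{align}

\subsection{The proof of Theorem \ref{ge}}
It suffices to prove $\mathscr P_N$ for $N>N_*$, assuming $\mathscr P_{N'}$ for $N_0\le N'<N$. Fix $\omega$ and $E$, and put
\[
\Lambda=[1,N],\quad n=\lfloor N^{c_1}\rfloor,\quad n_2=\lceil n^{2/\sigma}\rceil,\quad r=e^{-n},\quad A=N^{1-7\delta/8},\quad c_2=\frac{c_0}{200d}.
\]
Then $n\ge N_0$ and $6n_2<N$. So Lemma \ref{sing} applies at the scales $n$ and $n_2$.

Fix $x_0\in[0,1]^d$ such that
\begin{align}\label{far}
\varrho:=\min_{m\in\Lambda}\|x_0+m\omega\|_\T\ge e^{-2N^\sigma},
\end{align}
and let the minimum be attained at $m_0$. By \eqref{dc}, $\|x_0+m\omega\|_\T\ge\frac12\kappa N^{-\tau}$ for all other $m\in\Lambda$. Put $R=R(x_0)=c_2\min(\varrho,r)$. We estimate $T_\Lambda^{-1}$ on $Q(x_0,5R)$ in three steps.

\medskip
\noindent\textbf{Step 1: Reduction to a determinant.}
Take an $n$-partition of $\Lambda$. Let $B$ be the union of the block of $m_0$ and the blocks whose first site $m$ has $x_0+m\omega\in Y_n(E,\omega)$. Let $G=\Lambda\setminus B$. By \eqref{sub} and \eqref{c1},
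\begin{align}\label{Bsize}
n_2\,\#B\le Cn^{C_1+1+2/\sigma}N^{1-\delta}\le CA/n.
\end{align}
Let $\mathcal D$ be the polydisc of radius $7r$ about $x_0$. For $z\in\mathcal D$ and $t\in\C$, consider the matrix $T_\Lambda$ with potential $W(z+m\omega)$ at $m\ne m_0$ and potential $t$ at $m_0$. By (W2) and Cauchy's estimate, the potential at $m\neq m_0$ varies by at most $CN^\tau r\le e^{-n/2}$ on $\mathcal D$. Lemma \ref{sing}(1) therefore gives
\begin{align}\label{TG}
\|T_G^{-1}\|_{\g_N}\le e^n\quad\text{on }\mathcal D.
\end{align}
Let $S(z,t)$ be the Schur complement on $B$, and put $F=\det S$. This function is holomorphic in $z$ and affine in $t$. Since $\|S(z,t)\|_{\g_N}\le Ce^n+|t|$, \eqref{Bsize} gives
\begin{align}\label{Fup}
|F(z,t)|\le(Ce^n)^{\#B}(1+|t|)\le e^{A/2}(1+|t|).
\end{align}
For real $x\in\mathcal D$, put $f(x)=F(x,W(x+m_0\omega))$.

\medskip
\noindent\textbf{Step 2: A lower bound at one point.}
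We claim that
\begin{align}\label{one}
\max_{Q(x_0,5R)}|f|\ge\exp(-CAN^{2\sigma}).
\end{align}
By \eqref{mesY}, the set of $x$ with $x+m\omega\in Y_{n_2}(E,\omega)$ for some $m\in\Lambda$ has measure at most $CNn_2^2e^{-n^2}<(c_2r)^d$. Outside this set, Lemma \ref{sing}(1) gives $\|T_\Lambda^{-1}(E;x)\|_0\le e^{n_2}$. By \eqref{s2} and \eqref{Bsize}, it follows that
\begin{align}\label{gp}
\text{every cube of radius $c_2r$ in $\mathcal D$ contains a point with }|f|\ge e^{-A}.
\end{align}

\textit{Case 1}: $\varrho\ge r$. Then $R=c_2r$, and \eqref{one} follows from \eqref{gp}.

\textit{Case 2}: $\varrho<r$. Write $x_0=x_*+\varrho v_0$, where $x_*+m_0\omega\in\Z^d$ and $|v_0|=1$. By \eqref{gp}, there is $v\in Q(v_0,c_2)$ with $|f(x_*+rv)|\ge e^{-A}$. For $\Re s>-1$, the point $x_*+e^{-s}rv$ lies in $\mathcal D$. Using the extension in (W3), define
\[
g(s)=F\big(x_*+e^{-s}rv,\ W(e^{-s}rv)\big).
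\]
By \eqref{Fup}, $g$ satisfies the assumptions of Lemma \ref{half}. Take $t_0=\log(r/\varrho)\le2N^\sigma$. We obtain a real $s\in[t_0,t_0+c_2]$ with $|g(s)|\ge\exp(-CAN^{2\sigma})$. For this $s$ we have $g(s)=f(x_*+\varrho e^{t_0-s}v)$, and $x_*+\varrho e^{t_0-s}v\in Q(x_0,2R)$. This proves \eqref{one}.

\medskip
\noindent\textbf{Step 3: The measure estimate.}
By (W2) and \eqref{Fup}, $f$ extends holomorphically, with $|f|\le e^A$, to the polydisc of radius $100R$ about $x_0$. Apply Lemma \ref{cartan} on $Q(x_0,5R)$, with $CAN^{2\sigma}$ in place of $A$ and with $h=N^{2d\sigma}$. Outside a fraction $Ce^{-cN^{2\sigma}}$ of this cube,
\[
|f(x)|\ge\exp(-CAN^{(2d+2)\sigma})\ge\exp(-CN^{1-5\delta/8}).
\]
At such $x$, \eqref{s1}, \eqref{s2}, \eqref{Bsize} and \eqref{TG} give
\[
\|T_\Lambda^{-1}(E;x)\|_{\g_N}\le\exp(CN^{1-5\delta/8})\le e^{N^b}.
\]
By Vitali's covering lemma, there are disjoint cubes $Q(x_0,R(x_0))$ whose fivefold dilates cover all points satisfying \eqref{far}. These dilates have total volume at most $C$. The points violating \eqref{far} have measure at most $CNe^{-2N^\sigma}$. So the exceptional set in $\mathscr P_N$ has measure at most
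\[
Ce^{-cN^{2\sigma}}+CNe^{-2N^\sigma}\le e^{-N^\sigma}.
\]
This proves $\mathscr P_N$, and with it Theorem \ref{ge}.\qed

\section{Localization for the dual operator}\label{loc}

We eliminate double resonances as in \cite{BG00,Bou05}. We keep a measure bound that will let us treat every $\theta$ in \S\ref{acs}.

Fix an integer $q\ge(C_1+4)/\delta$. Let $M$ run over large powers of $2$, and put $n=\lfloor M^{c_3}\rfloor$, where $c_3>0$ is chosen below. For $x\in[0,1)^d$, let $\mathcal S_x$ be the set of $(\omega,y)\in[0,1]^{2d}$ for which there is $E'\in\R$ such that
\begin{itemize}
\item $E'$ is an eigenvalue of $K^{(n)}_{[-j,j]}(x)$ for some $1\le j\le n^q$;
\item $Y_n(E',\omega)$ contains $y$, and contains no ball of radius $e^{-n^{\sigma/2}}$.
\end{itemize}
Define the semi-algebraic set
\[
\mathcal B_M=\{(x,\omega):\ (\omega,\,x+m\omega\bmod\Z^d)\in\mathcal S_x\text{ for some }M\le|m|\le8M\}.
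\]

\begin{lem}\label{elim}
If $c_3$ is small and $M$ is large, then $\mes\mathcal B_M\le M^{-3/4}$.
\end{lem}
\begin{proof}
Fix $x$. In this proof, exponents $C$ depend only on $d$ and $q$. By (S1), $\mathcal S_x$ has degree at most $n^C$. For each $\omega$ there are at most $3n^{2q}$ values of $E'$. So Lemma \ref{sa}(1) gives $\mes\mathcal S_x\le n^Ce^{-n^{\sigma/2}}$. Apply (S3) with $r=200/M$. The graph of $\omega\mapsto x+m\omega\bmod\Z^d$ lies in at most $(|m|+2)^d$ affine $d$-planes. On each of them, the $\omega$-coordinate vectors have projections of length $(1+m^2)^{-1/2}<1/M$. Hence the section of $\mathcal B_M$ at $x$ has measure at most
\[
n^C\big(M^{-1}+M^{d+2}e^{-n^{\sigma/2}/(2d)}\big).
\]
This is at most $M^{-3/4}$ if $Cc_3\le\frac18$ and $M$ is large.
\end{proof}

\begin{lem}\label{decay}
Let $\omega\in DC_{\tau,\kappa}$, let $M$ be large, and let $(x,\omega)\notin\mathcal B_M$. Suppose $E\in I$, $K(x)\psi=E\psi$, $|\psi(l)|\le1+|l|$ and $|\psi(0)|\ge e^{-n}$. Then
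\[
|\psi(m)|\le e^{-\g M/2}\quad\text{for }2M\le|m|\le4M.
\]
\end{lem}
\begin{proof}
By \eqref{sub}, at most $n^{q-4}$ sites $|m|\le n^q$ satisfy $x+m\omega\in Y_n(E,\omega)$. So there is $j\in[n^q/4,n^q/2]$ such that the two intervals $[\pm j-n^2,\pm j+n^2]$ contain no such site. By Lemma \ref{sing}(1) and \eqref{poi}, $|\psi(l)|\le e^{-\g n^2/3}$ when $\big||l|-j\big|\le n^2/2$. For $|m|\le j$ we have
\[
(T_{[-j,j]}(E;x)\psi)(m)=-\sum_{|l|>j}\hat V(m-l)\psi(l).
\]
In each term, either the preceding bound applies to $\psi(l)$, or $|m-l|>n^2/2$. Thus $\|T_{[-j,j]}(E;x)\psi\|\le e^{-\g n^2/4}$. Since $|\psi(0)|\ge e^{-n}$, the matrix $K^{(n)}_{[-j,j]}(x)$ has an eigenvalue $E'$ with $|E-E'|\le2e^{-n}\le\eta$.

By \eqref{mesY}, $Y_n(E',\omega)$ contains no ball of radius $e^{-n^{\sigma/2}}$. As $(x,\omega)\notin\mathcal B_M$, we conclude that $x+m\omega\notin Y_n(E',\omega)$ for $M\le|m|\le8M$. Lemma \ref{sing}(1), with $P=E'-E$, gives $\|T_U^{-1}(E;x)\|_\g\le e^{8n^b}$ for $U=\pm[M,8M]$. Now apply \eqref{poi}.
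\end{proof}

Let $\mathcal B_M(\omega)$ be the section of $\mathcal B_M$ at $\omega$. By Lemma \ref{elim} and Fubini's theorem, a.e.\ $\omega\in DC_{\tau,\kappa}$ satisfies
\begin{align}\label{goodw}
\sum_MM^{1/2}\mes\mathcal B_M(\omega)<\infty.
\end{align}
We fix such an $\omega$ until the end of \S\ref{acs}.

\begin{proof}[Proof of Theorem \ref{al}]
We use the generalized eigenfunction expansion as in \cite{GK01}. Let $\mu_{ml}$ be the spectral measure of $K(x)$ for the pair $\delta_m,\delta_l$. Put
\[
\mathfrak m=\sum_m(1+|m|)^{-2}\mu_{mm},\qquad P_E(m,l)=\frac{d\mu_{ml}}{d\mathfrak m}(E).
\]
The mass of $\mathfrak m$ is at most $3$. For $\mathfrak m$-a.e.\ $E$, the kernel $P_E$ is positive semidefinite, and $P_E(m,m)\le(1+|m|)^2$. Its columns solve $K(x)\psi=E\psi$, because $\sum_jK(x)(m,j)\mu_{jl}(dE)=E\mu_{ml}(dE)$. So $\psi_E=P_E(\cdot,0)$ satisfies
\[
|\psi_E(m)|\le(1+|m|)\psi_E(0)^{1/2}\le1+|m|.
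\]
By \eqref{goodw}, a.e.\ $x$ lies in only finitely many $\mathcal B_M(\omega)$. For such $x$, and for $\mathfrak m$-a.e.\ $E\in I$ with $\psi_E(0)>0$, Lemma \ref{decay} gives $|\psi_E(m)|\le e^{-\g|m|/8}$ for all large $|m|$. Hence, on $I$, the measure $\mu_{00}=\psi_E(0)\mathfrak m$ is carried by eigenvalues. The projection of $\delta_0$ on each of the corresponding eigenspaces is $\mathfrak m(\{E\})\psi_E$, which has the stated decay.

Replacing $x$ by $x+l\omega$, we get the same conclusion for every $\delta_l$ and a.e.\ $x$. The Gram-Schmidt process in each eigenspace finishes the proof.
\end{proof}

\begin{lem}\label{tail}
There are numbers $t_M$ with $\sum_Mt_M<\infty$ such that every Borel function $g$ with $|g|\le\mathbf 1_I$ satisfies
\[
\int_{\T^d}\sum_{2M\le|m|\le4M}|\la\delta_m,g(K(x))\delta_0\ra|\,dx\le t_M.
\]
\end{lem}
\begin{proof}
We have $\la\delta_m,g(K(x))\delta_0\ra=\int g(E)\psi_E(m)\,d\mathfrak m$. Let $x\notin\mathcal B_M(\omega)$ and $2M\le|m|\le4M$. If $\psi_E(0)\ge e^{-n}$, then $|\psi_E(m)|\le e^{-\g M/2}$ by Lemma \ref{decay}. Otherwise $|\psi_E(m)|\le5Me^{-n/2}$. So the sum over $m$ is at most $CM^2e^{-n/2}$. For $x\in\mathcal B_M(\omega)$, the sum is at most $CM^{1/2}$ by the Cauchy-Schwarz inequality. The lemma now follows from \eqref{goodw}.
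\end{proof}

\section{Absolutely continuous spectrum}\label{acs}

The main step is the following lemma.

\begin{lem}\label{null}
Let $\mathcal N\subset I$ be a Borel set of Lebesgue measure zero. Then, for a.e.\ $x$, $K(x)$ has no eigenvalue in $\mathcal N$.
\end{lem}
\begin{proof}
Let $u$ belong to a countable dense family of finitely supported unit vectors, and let $C_*$ be a positive integer. Let $X$ be the set of $x\in[0,1]^d$ for which $K(x)$ has a unit eigenvector $\varphi$, with eigenvalue in $I$, such that
\[
|\varphi(m)|\le C_*e^{-\g|m|/8},\qquad|\la u,\varphi\ra|^2\ge0.9.
\]
By Bessel's inequality this eigenvalue is unique; call it $f(x)$. The admissible $\varphi$ form a compact subset of $\ell^2(\Z)$. Therefore $X$ is closed and $f$ is continuous on $X$. By Theorem \ref{al}, it suffices to prove that $\mes f^{-1}(\mathcal N)=0$ for each pair $u,C_*$. Below, $N$ is large depending on this pair.

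\medskip
\noindent\textbf{Step 1: Semi-algebraic approximation of $f$.}
Put $\ep_N=e^{-\g N/20}$ and $K_N=K^{(N)}_{[-N,N]}$. Let $\mu_{N,x}$ be the spectral measure of $K_N(x)$ for $u$. Define
\[
\Phi_N(x,E)=\ep_N\Im\la u,(K_N(x)-E-i\ep_N)^{-1}u\ra=\int\frac{\ep_N^2\,d\mu_{N,x}(\lambda)}{(\lambda-E)^2+\ep_N^2}.
\]
Let $f_N(x)$ be the largest $E\in I$ with $\Phi_N(x,E)\ge\frac12$, and let $D_N\subset[0,1]^d$ be the set where such an $E$ exists. By (S1), $f_N$ is semi-algebraic of degree at most $N^C$.

For $x\in X$ we have $\|(K_N(x)-f(x))\mathcal R_{[-N,N]}\varphi\|\le\ep_N^2$. So $\mu_{N,x}$ gives mass at least $0.8$ to the interval $|\lambda-f(x)|\le\ep_N/10$. It follows that $\Phi_N(x,f(x))>\frac12$, and that $\Phi_N(x,E)<\frac12$ when $|E-f(x)|>2\ep_N$. Thus
\begin{align}\label{ffN}
X\subset D_N,\qquad|f-f_N|\le2\ep_N\text{ on }X.
\end{align}

For every $x\in D_N$, $f_N(x)$ is within $\ep_N$ of $\spec K_N(x)$. So $|f_N(x)-E|\le\ep_N^{1/4}$ implies $\|T^{-1}_{[-N,N]}(E;x)\|\ge\frac12\ep_N^{-1/4}>e^{(2N+1)^b}$. Theorem \ref{ge} gives
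\begin{align}\label{weg}
\mes\{x\in D_N:\ |f_N(x)-E|\le\ep_N^{1/4}\}\le e^{-N^\sigma}\quad\text{for all }E\in I.
\end{align}

\medskip
\noindent\textbf{Step 2: Estimates of the derivatives of $f_N$.}
Let $O_N$ be the set of points near which $f_N$ and $f_{N+1}$ are both defined and $C^2$. It contains almost all of $X$. Each of the following conditions, for each sign and each $1\le i\le d$, defines a subset of $O_N$:
\begin{gather*}
|f_N-f_{N+1}|\le4\ep_N,\qquad\pm\partial_i(f_N-f_{N+1})>\ep_N^{1/2},\\
\pm\partial_i^2f_N>\ep_N^{-1/4},\qquad|\nabla f_N|\le\ep_N^{1/4}.
\end{gather*}
By (S1), these sets have degree at most $N^C$. Apply Lemma \ref{sa}(2) to them. For a.e.\ $x\in X$ and all $N\ge N(x)$, each of these sets contains the ball $\mathcal U_N$ of radius $N^{-C'}$ about $x$ or is disjoint from it. Fix such an $x$. We draw four conclusions for large $N$.
\begin{itemize}
\item By \eqref{ffN}, $x$ lies in the first set. So $\mathcal U_N\subset O_N$, and $|f_N-f_{N+1}|\le4\ep_N$ on $\mathcal U_N$.
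\item We have $|\partial_i(f_N-f_{N+1})|\le\ep_N^{1/2}$ on $\mathcal U_N$. Otherwise $f_N-f_{N+1}$ would vary by at least $\ep_N^{1/2}N^{-C'}>8\ep_N$ on $\mathcal U_N$.
\item We have $|\partial_i^2f_N|\le\ep_N^{-1/4}$ on $\mathcal U_N$. Otherwise a second difference of $f_N$ would have modulus at least $\frac14\ep_N^{-1/4}N^{-2C'}$, whereas $f_N$ takes values in $I$.
\item We have $|\nabla f_N(x)|>\ep_N^{1/4}$. Otherwise $|f_N-f_N(x)|\le\ep_N^{1/4}$ on $\mathcal U_N$. This contradicts \eqref{weg}, since $\mes\mathcal U_N\ge cN^{-dC'}$.
\end{itemize}
By the second conclusion, $\nabla f_N(x)$ converges to some $\zeta\in\R^d$, with error at most $C\ep_N^{1/2}$. By the fourth, $\zeta\ne0$.

\medskip
\noindent\textbf{Step 3: The preimage of $\mathcal N$.}
Let $e_i$ be a coordinate vector with $\zeta_i\ne0$. Suppose $x+te_i\in X$, where $t\ne0$ is small. Choose $N$ with $\ep_{N+1}^{1/2}<|t|\le\ep_N^{1/2}$. Then $x+te_i\in\mathcal U_N$. By \eqref{ffN} and Taylor's formula for $f_N$,
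\[
|f(x+te_i)-f(x)-t\zeta_i|\le4\ep_N+C\ep_N^{1/2}|t|+\ep_N^{-1/4}t^2\le C|t|^{3/2}.
\]
Hence almost all of $X$ is covered by the Borel sets
\[
X_{i,j}=\{x\in X:\ |f(x+te_i)-f(x)|\ge|t|/j\text{ whenever }|t|<1/j,\ x+te_i\in X\},
\]
where $1\le i\le d$ and $j\ge1$. Take a segment in direction $e_i$ of length less than $1/j$. On its intersection with $X_{i,j}$, the function $f$ is injective and has a Lipschitz inverse. So $f^{-1}(\mathcal N)\cap X_{i,j}$ meets the segment in a set of length zero. By Fubini's theorem, $\mes f^{-1}(\mathcal N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
Define complex measures on $I$ by
\[
\nu_m(\mathcal A)=\int_{\T^d}\la\delta_m,\mathbf 1_{\mathcal A}(K(x))\delta_0\ra\,dx.
\]
If $\mathcal N\subset I$ is a Borel null set, then $\mathbf 1_{\mathcal N}(K(x))=0$ for a.e.\ $x$, by Theorem \ref{al} and Lemma \ref{null}. Thus every $\nu_m$ is absolutely continuous.

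Let $\mu_\theta$ be the spectral measure of $H(\theta)$ for $\delta_0$. Let $g$ be continuous, with compact support in the interior $I^\circ$ of $I$. The function $\theta\mapsto\int g\,d\mu_\theta$ is continuous. By \eqref{four}, its Fourier coefficients are $\int g\,d\nu_m$. By Lemma \ref{tail} they are summable, and for \emph{every} $\theta$,
\[
\Big|\int g\,d\mu_\theta-\sum_{|m|<2M}\ee(m\theta)\int g\,d\nu_m\Big|\le\sup|g|\sum_{M'\ge M}t_{M'}.
\]
So on $I^\circ$ the measure $\mu_\theta$ is a limit, in total variation, of absolutely continuous measures. It is therefore absolutely continuous there.

The spectral measure of $H(\theta)$ for $\delta_n$ is $\mu_{\theta+n\cdot\omega}$. Hence $H(\theta)$ is purely AC on $I^\circ$. Its spectral subspace for $I^\circ$ is nonzero, because $E_0\in I^\circ\cap\spec H(\theta)$.
\end{proof}

\section{Absence of eigenvalues}\label{abs}

\begin{proof}[Proof of Theorem \ref{noev}]
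We use Delyon's duality argument \cite{Del87}, in the Green's function form found in \cite{SW24}. Let $\omega\in DC_{\tau,\kappa}$, $E\in I$ and $H(\theta)\psi=E\psi$ with $\psi\in\ell^2(\Z^d)$. Put
\[
\hat\psi(x)=\sum_n\psi(n)\ee(-n\cdot x),\qquad\varphi_x(m)=\ee(-m\theta)\hat\psi(x+m\omega).
\]
Taking Fourier transforms gives $K(x)\varphi_x=E\varphi_x$ for a.e.\ $x$. The function $\sum_m(1+|m|)^{-2}|\varphi_x(m)|^2$ is integrable in $x$. So $|\varphi_x(m)|\le C_x(1+|m|)$ for a.e.\ $x$.

By Theorem \ref{ge} and the Borel-Cantelli lemma, a.e.\ $x$ satisfies $\|T^{-1}_{[-N,N]}(E;x)\|_\g\le e^{(2N+1)^b}$ for all large $N$. Letting $N\to\infty$ in \eqref{poi}, we get $\hat\psi(x)=\varphi_x(0)=0$ for a.e.\ $x$. Hence $\psi=0$.
\end{proof}

\appendix
\section{}\label{app}

\begin{proof}[Proofs concerning Remark \ref{ex}]
We first check that in both examples $W$ is real analytic on $\T^d\setminus\{0\}$, and that near $0$
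\begin{align}\label{form}
W=h+c\,\mathcal Q^{\alpha/2}(\log\mathcal Q)^\iota,\qquad\iota\in\{0,1\},\quad c\in\R.
\end{align}
Here $h$ and $\mathcal Q$ are holomorphic near $0$, and $\mathcal Q(z)=c'z\cdot z+O(|z|^3)$ with $c'>0$.

For Example 1, use $\pi^{-a/2}\Gamma(a/2)|k|^{-a}=\int_0^\infty t^{a/2-1}e^{-\pi t|k|^2}dt$, where $\Gamma$ is Euler's function. The range $t>1$ contributes an entire function to $W$. Poisson summation in the range $t<1$ gives
\[
-\pi^{-a/2}\Gamma(a/2)W(x)=(\text{entire})+\sum_{j\in\Z^d}\mathcal E(\pi|x+j|^2),\qquad\mathcal E(w)=\int_1^\infty t^{-1-\alpha/2}e^{-wt}dt.
\]
The exponential integral $\mathcal E$ is holomorphic for $\Re w>0$ and decays exponentially as $\Re w\to\infty$. It equals an entire function plus a multiple of $w^{\alpha/2}$ if $\alpha/2\notin\Z$, and an entire function plus a multiple of $w^{\alpha/2}\log w$ otherwise. This proves both assertions.

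For Example 2, $W=\mathcal Q^s-\int_{\T^d}\mathcal Q^s$ with $\mathcal Q(x)=4\sum_i\sin^2\pi x_i$, and $\alpha=2s$. The bounds $c|k|^{-d-2s}\le J(k)\le C|k|^{-d-2s}$ are known; see \cite[\S2.1]{Sla18} and \cite{GRM20}.

Now (W1) is immediate from \eqref{form}. Away from $0$, (W2) follows by compactness. If $x$ is small and real and $|z-x|\ll|x|$, then $|\mathcal Q(z)-c'|x|^2|\le\frac12c'|x|^2$. This gives (W2) near $0$.

For (W3), write $\mathcal Q(e^{-s}y)=e^{-2s}|y|^2q_y(s)$. If $|y|$ is small, then $|q_y(s)-c'|\le c'/2$ on $\Re s>-1$. So $2\log|y|-2s+\log q_y(s)$ is a holomorphic branch of $\log\mathcal Q(e^{-s}y)$ there. With this branch, the second term in \eqref{form} has modulus at most $C|y|^\alpha(1+|s|+|\log|y||)\le C(1+|s|)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{approx}]
Subdivide $[0,1)^d$ dyadically. Stop at a cube when its side is at most $c_0/(10d)$ times its distance to $\Z^d$, or when its side is at most $e^{-C'n}$. Boundedly many cubes of each size occur, so there are at most $Cn$ in all. On a cube of the first kind, let $W_n$ be the Taylor polynomial of $W$ of degree $Cn$ at the center. By (W2) and Cauchy's estimates, the error is at most $e^{-n}$. The remaining cubes lie within $Ce^{-C'n}$ of $\Z^d$. On them put $W_n=W(0)$. By (W1), the error is at most $e^{-n}$ if $C'$ is large.
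\end{proof}

\end{document}
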